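\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsthm,amssymb,times,mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\def\set{\setcounter{equation}{\value{theorem}}\addtocounter{theorem}{1}}
\numberwithin{equation}{subsection}
\def\sset{\setcounter{subsubsection}{\value{theorem}}\addtocounter{theorem}{1}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newenvironment{pfclaim}{\noindent{\em Proof of the claim. }}{\hfill$\Diamond$\smallskip}

\def\A{{\mathbb A}}
\def\D{{\mathbb D}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
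\def\cF{{\mathscr F}}
\def\cH{{\mathscr H}}
\def\cL{{\mathscr L}}
\def\cO{{\mathscr O}}
\def\cHom{\mathscr{H}\!om}
\def\cIsom{\mathscr{I}\!som}
\def\sD{\mathsf{D}}
\def\Dbr{\mathsf{D}^b_{\mathrm{br}}}
\def\pD{{}^{\mathfrak p}\mathsf{D}}
\def\bD{\mathbf{D}}
\def\ad{\mathrm{ad}}
\def\rk{\mathrm{rk}}
\def\ssw{\mathsf{sw}}
\def\eps{\varepsilon}
\def\La{\langle}
\def\Ra{\rangle}
\renewcommand\phi{\varphi}

\begin{document}
\title{Perverse sheaves with bounded ramification in $p$-adic analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
This paper takes up a question left open by L.~Ramero in the introduction of \cite{Ram2}, and it builds on his articles \cite{Ram0} and \cite{Ram1}. Let $K$ be a complete and algebraically closed $p$-adic field. Our aim is to construct, on algebraic varieties of any dimension over $K$, a category of analytic \'etale sheaves that is stable under the six operations and under the Fourier transform, and to develop the theory of its perverse objects.

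The difficulty comes from the kernel of the Fourier transform. This is a rank one local system $\cL_\psi$ on $(\A^1_K)^\ad$, made from the $p$-adic logarithm. Its monodromy is infinite, so it is not algebraic, and it requires an infinite coefficient field such as $\Lambda=\overline\F_\ell$. With such coefficients a local system on an affine curve can have infinite dimensional cohomology. Ramero showed that the cohomology is finite exactly when the Swan conductors at infinity are finite, a condition he called {\em bounded ramification}. He asked whether the formalism of perverse sheaves can be carried over to this setting, and he observed that any answer must incorporate that condition.

We show that no other condition is needed. For a variety $X$ over $K$, let $\Dbr(X)$ be the category of bounded Zariski constructible complexes of $\Lambda$-modules on $X^\ad$ whose cohomology sheaves have bounded ramification on every curve mapping to $X$. The bound is not assumed to be uniform in the curve.

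\begin{maintheorem}
Let $\Lambda$ be an algebraic extension of\/ $\F_\ell$, where $\ell\neq p$.
\begin{enumerate}
\item The categories $\Dbr(X)$ are stable under $f^*$, $Rf_*$, $Rf_!$, $Rf^!$, $\otimes$ and $R\cHom$, for arbitrary morphisms $f$ of varieties. Verdier biduality and generic base change hold in them.
\item They contain every system of categories of bounded Zariski constructible complexes that is stable under $f^*$ and $Rf_!$.
\item $\Dbr(X)$ has a self-dual perverse $t$-structure. Perverse sheaves have finite length, the simple ones are the intermediate extensions of irreducible local systems, and Artin's theorem on affine morphisms holds.
\item Ramero's Fourier transform on any vector bundle is a $t$-exact equivalence of these categories, and it commutes with duality.
\end{enumerate}
\end{maintheorem}

In particular, a Zariski constructible sheaf with finite dimensional cohomology on all curves has finite dimensional cohomology on the whole variety.

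The closest earlier result is \cite[Th.2.3.30]{Ram2}, which says that the Fourier transform of a sheaf with bounded ramification on the affine line is again Zariski constructible with bounded ramification. Its proof uses the inversion formula, so it does not extend to other direct images. Bhatt and Hansen \cite{BH} have since constructed the six operations and perverse sheaves for Zariski constructible complexes on rigid spaces, and Zhou \cite{Zho} has added a Fourier transform for monodromic complexes. Their torsion coefficient rings are finite. As Ansch\"utz and Le Bras point out in \cite{ALB}, this prevents a direct application of \cite{BH} to Ramero's transform. For finite $\Lambda$ a local system is trivialized by a finite covering, and finite coverings of varieties are algebraic. For $\cL_\psi$ and the sheaves built from it there is no such reduction.

The plan of the proof is to control one quantity, the radius of the discs on which a local system is constant. We first prove a theorem of Hartogs type: bounded ramification along the lines of an open subset of $\A^n$ forces this radius to be bounded below polynomially near the boundary (theorem \ref{th_Hartogs}). We then show that in an algebraic family of curves the Swan conductor is constant on a {\em Zariski} open subset of the base (proposition \ref{prop_generic}). For this we attach to the family a subharmonic function on the base which has a logarithmic pole wherever the conductor drops. A curve of low degree through many such points would carry too many poles. The same function governs the ramification of the direct images at the boundary of the base.

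Subharmonicity rests on an elementary remark (proposition \ref{prop_convex}). For a large power $q$ of $p$, the curve $w\mapsto(w^q,\lambda w)$ in the $(t,x)$-plane is almost parallel to the $t$-axis when one looks at valuations, while its tangent is $p$-adically almost parallel to the $x$-axis. Ramero's convexity theorem on this curve therefore gives convexity, in the parameter $t$, of the ramification in the direction $x$.

These steps have relatives elsewhere. Semicontinuity of conductors is due to Deligne and Laumon \cite{Lau1} in positive characteristic, and to Andr\'e \cite{And} for meromorphic connections. Kedlaya and Xiao \cite{KX} prove convexity in a parameter for radii of $p$-adic differential modules. The counting of poles is reminiscent of Bombieri's argument in \cite{Bom}. Once $Rf_!$ is under control, we follow the methods of Deligne \cite{Del} and of \cite{BBD}, together with a tensor power argument taken from Bhatt and Mathew \cite[\S7]{BM}.

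Chapter \ref{chap_Swan} is local. Sections \ref{sec_transport} and \ref{sec_Swan} express the Swan conductor in terms of discs, and sections \ref{sec_convex} and \ref{sec_Jensen} study its variation. Chapter \ref{chap_finite} is global. The analytic part ends with section \ref{sec_families}, and the four assertions above are proved in theorem \ref{th_six}, proposition \ref{prop_maximal}, theorems \ref{th_perverse} and \ref{th_Artin}, and theorem \ref{th_Fourier}. We work with torsion coefficients, and we do not address the part of Ramero's question that concerns weights. No classification of local monodromy is used.

\section{Variation of the Swan conductor}\label{chap_Swan}

\subsection{Parallel transport}\label{sec_transport}
We fix an algebraically closed field $K$ of characteristic zero, complete for a rank one valuation $v$ of residue characteristic $p>0$. We write $v$ additively, with $v(p)=1$, and $K^+$ is its valuation ring. The valuation of a tuple is the least valuation of its entries. An {\em overfield} is a complete algebraically closed rank one extension of $K$. Everything in this chapter applies to overfields as well as to $K$. We set
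$$
\D(z,\beta):=\{x~|~v(x-z)\geq\beta\}
$$
and call $\beta$ the {\em depth} of this disc.

A {\em variety} is a separated $K$-scheme of finite type. Sheaves and cohomology on a variety $X$ always refer to the \'etale site of the adic space $X^\ad$. A {\em point} of $X$ is an element of $X(L)$ for some overfield $L$; it lies over a rank one point of $X^\ad$. Arbitrary elements of $X^\ad$ are called {\em adic points}.

We fix an algebraic extension $\Lambda$ of $\F_\ell$, with $\ell\neq p$. A {\em local system} is a locally constant $\Lambda$-module of finite rank. On an affinoid, a local system is trivialized by a finite \'etale covering (\cite[Prop.2.1.11]{Ram2}), hence is defined over a finite subfield of $\Lambda$.

\sset\subsubsection{}\label{subsec_Huber}
We use the formal properties of $Rf_!$ and $Rf^!$ from \cite[Ch.5, Ch.7]{Hu2}: base change, the projection formula, compatibility with increasing unions of open subsets, and Poincar\'e--Verdier duality (see \cite[Lemma 2.3.10]{Ram2} for our coefficients). We also use the following facts about spaces locally of finite type over $K$. Here ``constructible'' has Huber's meaning, and refers to the constructible subsets of the adic space.
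\begin{itemize}
\item[(a)] If $f$ is smooth, separated and quasi-compact, $R^if_!$ of a local system is constructible (\cite[Th.6.2.2]{Hu2}).
\item[(b)] If $f$ comes from a morphism of varieties, $R^if_!$ of a local system is overconvergent (\cite[Cor.8.2.4]{Hu2}).
\item[(c)] A constructible and overconvergent module is a local system (\cite[Lemma 2.7.11]{Hu2}).
\item[(d)] A constructible module vanishes if its stalks at the rank one points vanish (\cite[Cor.4.2]{Hu1}).
\end{itemize}

\sset\subsubsection{}\label{subsec_constant}
Let $F$ be a local system on an affinoid subdomain $W$ of $\A^n$, and $\beta\in v(K^\times)$. We say that $F$ is {\em $\beta$-constant on $W$} if $W$ is stable under translation by $\D(0,\beta)^n$, and the inverse images of $F$ under the two maps
$$
W\times\D(0,\beta)^n\to W\qquad(z,\tau)\mapsto z,\quad(z,\tau)\mapsto z+\tau
$$
are isomorphic. The isomorphism can then be chosen to be the identity for $\tau=0$. Using only translations along the $i$-th axis, we define {\em $\beta$-constancy in the $i$-th direction}. If this holds in every direction, then $F$ is $\beta$-constant. We shall often use the following consequence of the definition. If $F$ is $\beta$-constant on $W$, and $\phi,\phi':T\to W$ are morphisms defined over an overfield, then
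\set\begin{equation}\label{eq_rigid}
v(\phi-\phi')\geq\beta\quad\Rightarrow\quad\phi^*F\simeq\phi'^*F.
\end{equation}

\sset\subsubsection{}\label{subsec_Taylor}
Let $F$ be a local system on an affinoid subdomain $Y\subset\A^n$. The sheaf $\cIsom(p_1^*F,p_2^*F)$ on $Y\times Y$ is represented by a disjoint union of finite \'etale coverings. Let $I$ be the union of the finitely many connected components that meet the identity section over the diagonal. Differentiation with respect to the last coordinate of the second factor extends to a derivation $\partial$ of $\cO(I)$. For $g\in\cO(I)$, let $g_j\in\cO(Y)$ be the restriction of $\partial^jg/j!$ to the identity section. Let $e_n$ be the last basis vector.

\begin{lemma}\label{lem_Taylor}
With this notation, the following holds.
\begin{enumerate}
\item Let $W\subset Y$ be an affinoid subdomain, stable under translation by $\D(0,\beta)e_n$. Then $F$ is $\beta$-constant on $W$ in the $n$-th direction if and only if $\sum_jg_j\tau^j$ converges on $W\times\D(0,\beta)$ for every $g\in\cO(I)$.
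\item Let $z$ be a point such that the disc $z+\D(0,\beta)e_n$ lies in $Y$ and $F$ is constant on it. Then $v(g_j(z))+j\beta\geq\inf_Iv(g)$ for all $g$ and $j$.
\item $F$ is $\beta$-constant on $Y$ for all sufficiently large $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
An isomorphism as in \eqref{subsec_constant}, equal to the identity for $\tau=0$, is a lifting of $(z,\tau)\mapsto(z,z+\tau e_n)$ to $\cIsom(p_1^*F,p_2^*F)$. It lands in $I$ because discs are connected. As $I$ is \'etale over $Y\times Y$, the inverse image of $g$ under this lifting has Taylor series $\sum g_j\tau^j$. Conversely, if these series converge, they define a homomorphism of $\cO(Y\times Y)$-algebras $\cO(I)\to\cO(W\times\D(0,\beta))$, hence such a lifting. This proves (i). The same argument on a single disc, with Cauchy's inequality, gives (ii). Finally, $Y$ is stable under small translations, $\partial$ is a bounded operator, and $v(j!)\leq j$. So (iii) follows from (i), applied in each direction.
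\end{proof}

\subsection{The Swan function}\label{sec_Swan}
Let $F$ be a local system on an annulus or a punctured disc with coordinate $x$. Let $\eta_b$ be the Gauss point of $\D(0,b)$. The sum of the breaks of $F$ at $\eta_b$, in the sense of Huber \cite{Hu3}, is a real number $\delta_F(b)\geq0$, which we measure with $v$. We shall use the following results of \cite[Prop.4.1.15, Lemma 3.3.8]{Ram1} (see also \cite[\S3.3.1]{Ram2}).

{\em The function $\delta_F$ is continuous, convex and piecewise linear, with integer slopes. It is additive in short exact sequences, and it is unchanged by passage to an overfield.}

On a punctured disc, the limit of the slopes for $b\to+\infty$ is the {\em Swan conductor} $\ssw(F)\in\mathbb N\cup\{+\infty\}$. One says that $F$ has {\em bounded ramification} if $\ssw(F)$ is finite.

\sset\subsubsection{}\label{subsec_breaks}
We recall the definition of $\delta_F(0)$. Choose a finite Galois covering $Y$ of the circle $\{v(x)=0\}$ that trivializes $F$, and a point $y$ above $\eta_0$. The inertia group $P$ of $y$ is a $p$-group. Let $u$ be a function near $y$ whose reduction is a uniformizer at a smooth point of the residue curve of $y$. Set $i(\sigma):=v_y(\sigma u-u)$ for $\sigma\in P$. The upper numbering is given by
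$$
P^{\phi(\gamma)}:=\{\sigma\in P~|~i(\sigma)\geq\gamma\}\qquad\text{where}\quad\phi(\gamma):=\sum_{\sigma\in P}\min(\gamma,i(\sigma)).
$$
The breaks are the values of $\beta$ at which the dimension of the $P^\beta$-invariants in the stalk of $F$ jumps. Hence $\delta_F(0)$ is the integral over $\beta>0$ of the codimension of these invariants.

A point $x_0$ lying over $\eta_b$ is called {\em generic of depth $b$}. For $\beta>0$, every point of $\D(x_0,b+\beta)$ is again generic of depth $b$. We put
$$
h_F(b,\beta):=\dim H^0(\D(x_0,b+\beta),F).
$$
This does not depend on $x_0$, since any two choices generate isomorphic valued fields. The next lemma is a form of Temkin's description of the Herbrand function \cite[Th.4.5.2]{Tem}.

\begin{lemma}\label{lem_integral}
We have $\delta_F(b)=\int_0^\infty(\rk F-h_F(b,\beta))\,d\beta$.
\end{lemma}
\begin{proof}
After enlarging $K$ and rescaling $x$, we may assume that $b=0$. Let $y_0\in Y(L)$ lie over $y$ and over $x_0$. Its image in the canonical reduction of $Y_L$ is a smooth point with stabilizer $P$. The reduction of $u-u(y_0)$ is a uniformizer there, because the reduction of $u$ is separating. So the residue class of $y_0$ is an open unit disc with coordinate $u-u(y_0)$ (\cite[Prop.2.2]{BL}). It is a Galois covering of the residue class of $x_0$, with group $P$. On it we have
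$$
v(x-x_0)=\sum_{\sigma\in P}v(u-u(\sigma y_0)).
$$
It follows that the preimage of $\D(x_0,\phi(\gamma))$ in this class is the union of the $P$-translates of the disc $\{v(u-u(y_0))\geq\gamma\}$. The stabilizer of that disc is $P^{\phi(\gamma)}$. Thus $P^\beta$ is the monodromy group of $Y$ over $\D(x_0,\beta)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem_criterion}
For a local system $F$ on a punctured disc, the following are equivalent:
\begin{itemize}
\item[(a)] $F$ has bounded ramification.
\item[(b)] There is an $N$ such that, for all large integers $b$, the sheaf $F$ is constant on $\D(x_0,Nb)$ for $x_0$ generic of depth $b$.
\item[(c)] There is an $N$ such that $F$ is constant on $\D(z,Nv(z))$ for every point $z$ with $v(z)$ large.
\end{itemize}
\end{lemma}
\begin{proof}
Clearly (c) implies (b). By lemma \ref{lem_integral}, (b) gives $\delta_F(b)=O(b)$ on the integers, and (a) follows by convexity. Assume (a), so that $\delta_F(b)\leq Mb$ for large $b$, with $M$ an integer. Given $z$, replace $K$ by an overfield containing $z$, and put $b:=v(z)$. The integrand of lemma \ref{lem_integral} is non-increasing with integer values, so $F$ is constant on $\D(x_0,(M+2)b)$. The supremum norm of a function on the circle $\{v(x)=b\}$ is attained at $x_0$. Hence lemma \ref{lem_Taylor}(ii) and (i) show that $F$ is $(M+3)b$-constant on this circle.
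\end{proof}

By this criterion, bounded ramification is preserved by tensor products and duals. By additivity, it is preserved by subquotients and extensions.

\sset\subsubsection{}\label{subsec_truncate}
Let $\overline C$ be a smooth connected projective curve, $\Sigma\subset\overline C(K)$ a finite non-empty set, and $F$ a local system on $C:=\overline C\setminus\Sigma$. Choose disjoint closed discs around the points $z\in\Sigma$, with coordinates $x_z$ vanishing at $z$, and let $\delta_z$ be the corresponding Swan functions. For a tuple $\underline b=(b_z)$ in their ranges and in $v(K^\times)$, let $C(\underline b)$ be the affinoid obtained by removing the sets $\{v(x_z)>b_z\}$. Huber's formula \cite[Cor.10.3]{Hu3} reads
\set\begin{equation}\label{eq_GOS}
\chi_c(C(\underline b),F)=\rk F\cdot\chi_c(C,\Lambda)-\sum_{z\in\Sigma}\delta'_z(b_z)
\end{equation}
where $\delta'_z$ is the right derivative. The following consequences are implicit in \cite[\S2.3]{Ram2}.

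\begin{lemma}\label{lem_truncate}
\begin{enumerate}
\item The groups $H^i_c(C(\underline b),F)$ vanish for $i\neq1,2$. When $\underline b$ increases, the transition maps are injective for $i=1$ and surjective for $i=2$.
\item $H^\bullet_c(C,F)$ is finite dimensional if and only if $F$ has bounded ramification at every point of $\Sigma$.
\item If each $\delta_z$ is affine on $[b_z,+\infty[$, then $R\Gamma_c(C(\underline b),F)\to R\Gamma_c(C,F)$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
A local system has no non-zero section with proper support on a connected space that is not proper. Applied to $C(\underline b)$, and to the half-open annuli that make up $C(\underline b')\setminus C(\underline b)$, this gives the vanishing of $H^0_c$ and the injectivity. The map on $H^2_c$ is dual to a restriction map on $H^0$, which is injective. This proves (i). Since $H^i_c(C,F)$ is the colimit of these groups, (ii) and (iii) follow from \eqref{eq_GOS}.
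\end{proof}

\subsection{Convexity with respect to a parameter}\label{sec_convex}
Let $T$ and $A$ be closed annuli, with coordinates $t$ and $x$, and let $F$ be a local system on $T\times A$. For a point $t_0$ of $T$, let $F_{t_0}$ be the restriction of $F$ to $\{t_0\}\times A$. We set $\delta(a,b):=\delta_{F_{t_0}}(b)$, where $t_0$ is generic of depth $a$.

\begin{proposition}\label{prop_convex}
For $b$ in the interior of its range, $a\mapsto\delta(a,b)$ is convex.
\end{proposition}
\begin{proof}
We may assume that $v(K^\times)=\R$. Let $\lambda\in L$ be generic of depth $b$ over $K$. For a large power $q$ of $p$, consider the morphism over $L$
$$
\phi_q:\{w~|~w^q\in T\}\to T\times A\qquad w\mapsto(w^q,\lambda w).
$$
Let $w_0$ be generic of depth $a/q$ over $L$, and put $(t_0,x_0):=\phi_q(w_0)$. The elements $t_0^ix_0^j=\lambda^jw_0^{qi+j}$ are pairwise distinct monomials in $\lambda$ and $w_0$, so they are orthogonal over $K$. Hence $t_0$ is generic of depth $a$ over $K$, and $x_0$ is generic of depth $b+a/q$ over the completed algebraic closure of $K(t_0)$.

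Fix $\eps>0$. For $\beta\geq\eps$, compare the two maps $\D(0,\beta)\to T\times A$ given by
$$
\tau\mapsto\phi_q(w_0(1+\tau))=(t_0(1+\tau)^q,x_0(1+\tau))\qquad\text{and}\qquad\tau\mapsto(t_0,x_0(1+\tau)).
$$
As $q\to\infty$, the function $(1+\tau)^q$ tends to $1$ uniformly on $\D(0,\eps)$. By lemma \ref{lem_Taylor}(iii) and \eqref{eq_rigid}, the two inverse images of $F$ are therefore isomorphic once $q$ is large, in terms of $\eps$ and $F$ only. This says that
$$
h_{\phi_q^*F}(a/q,\beta)=h_{F_{t_0}}(b+a/q,\beta)\qquad\text{for all $\beta\geq\eps$.}
$$
By lemma \ref{lem_integral} we get $|\delta_{\phi_q^*F}(a/q)-\delta(a,b+a/q)|\leq\eps\cdot\rk F$. Since $\delta(a,\cdot)$ is continuous, $\delta(a,b)$ is the limit of $\delta_{\phi_q^*F}(a/q)$ for $q\to\infty$. Each of the latter is a convex function of $a$.
\end{proof}

\subsection{A Jensen inequality}\label{sec_Jensen}
Let $T$ be a smooth adic space over $K$. A {\em family of germs} over $T$ is a local system $E$ on $\Omega\setminus(T\times\{0\})$, where $\Omega$ is an open neighborhood of $T\times\{0\}$ in $T\times\A^1$. Over a quasi-compact part of $T$, the set $\Omega$ contains the product of that part with a fixed disc. For each point $s$ of $T$ we get a local system $E_s$ on a punctured disc, and we write $\delta(s,b)$ for its Swan function.

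Suppose that $m$ is an integer with $\ssw(E_s)\leq m$ for all $s$. Then $\delta(s,b)-mb$ is non-increasing in $b$, and we set
\set\begin{equation}\label{eq_def-c}
c(s):=\lim_{b\to+\infty}(\delta(s,b)-mb)\in\R\cup\{-\infty\}.
\end{equation}
This depends only on the rank one point under $s$. Since the slopes are integers, {\em $c(s)$ is finite if and only if $\ssw(E_s)=m$}. The function $c$ has three further properties.
\begin{itemize}
\item It is bounded above near each $K$-point of $T$, by lemmas \ref{lem_Taylor}(iii) and \ref{lem_integral}.
\item If $T$ is an annulus, $a\mapsto c(\eta_a)$ is convex, by proposition \ref{prop_convex}. On an open interval it is therefore either finite or identically $-\infty$.
\item If $g:T\to T'$ is finite \'etale of degree $d$, the function attached to $g_*E$ and the bound $dm$ is $s'\mapsto\sum_{g(s)=s'}c(s)$. The sum is over the geometric fibre.
\end{itemize}

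\begin{proposition}\label{prop_Jensen}
Let $\overline C$ be a smooth connected projective curve, $\Sigma\subset\overline C(K)$ a finite set, and $E$ a family of germs over $C:=\overline C\setminus\Sigma$ with $\ssw(E_s)\leq m$ for all $s$. For $z\in\Sigma$ let $\pi_z$ be a local coordinate at $z$, and let $\nu_z$ be a real number such that
$$
c\leq-\nu_z\cdot v(\pi_z)+O(1)\qquad\text{near $z$.}
$$
If $c$ is finite on a neighborhood of some $z_0\in C(K)$, then $\sum_{z\in\Sigma}\nu_z\leq0$.
\end{proposition}
\begin{proof}
We may assume that $v(K^\times)=\R$. We may add to $\Sigma$ any $K$-point $z$, with $\nu_z:=0$. Choose a non-constant function $t:\overline C\to\P^1$ whose only pole is $z_0$. Enlarge $\Sigma$ to a union of fibres of $t$ that contains $z_0$ and the ramification points, and replace $E$ by $t_*E$. If $t$ has ramification index $e$ at $z$, a nearby fibre has $e$ points close to $z$, and at each of them $v(\pi_z)=v(t-t(z))/e+O(1)$. So the numbers $\nu_z$ add up along the fibres. We are thus reduced to the case where $C=\A^1\setminus\Sigma_0$, and $c$ is finite and bounded above near $\infty$. We must show that $\sum_{z\in\Sigma_0}\nu_z\leq0$.

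For $z\in K$, let $c_z(a)$ be the value of $c$ at the Gauss point of $\D(z,a)$. Call $a$ {\em exceptional} for $z$ if $a=v(z-z')$ for some $z'\in\Sigma_0$. The function $c_z$ is convex on each open interval without exceptional values. To cross an exceptional value we use the following claim, stated for the unit disc. It applies to every disc after an affine change of coordinate.

\begin{claim}\label{cl_vertex}
There are elements $z_1=0,z_2,\dots,z_q$ of $K^+$, with distinct residue classes, such that these classes cover $\Sigma_0\cap K^+$ and the function
$$
\Phi(a):=\begin{cases}q\cdot c_0(a/q)&\text{for $a\leq0$}\\ \sum_ic_{z_i}(a)&\text{for $a>0$}\end{cases}
$$
is convex near $a=0$.
\end{claim}
\begin{pfclaim}
We use a device of Abhyankar. Let the $z_i$ lift the elements of the finite additive group generated by the residue classes of $\Sigma_0\cap K^+$, and put $Q(t):=\prod_i(t-z_i)$. The reduction of $Q$ is a separable additive polynomial, so its derivative is a non-zero constant. Hence, for small $\eps$, the map $Q$ is finite \'etale over the annulus $\{-\eps\leq v\leq\eps\}$. The preimage of this annulus avoids $\Sigma_0$. Then $\Phi(a)$ is the value at $\eta_a$ of the function attached to $Q_*E$.
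\end{pfclaim}

Each $c_z$ is finite for $a\ll0$. By convexity and the claim, it is finite everywhere. For non-exceptional $a$, let $\mu_z(a)$ be minus the right derivative of $c_z$. In the situation of the claim, we have
\set\begin{equation}\label{eq_vertex}
\mu_0(-\eps)\geq\sum_i\mu_{z_i}(\eps)\qquad\text{for small $\eps>0$.}
\end{equation}
We now show that $\mu_z(a)\geq\sum\nu_{z'}$, where $z'$ runs over $\Sigma_0\cap\D(z,a)$. We argue by induction on the cardinality of this set. If the set is not empty, we may take $z$ in it. If it has at most one element, then $c_z$ is convex on $[a,+\infty[$ and bounded above there by $a'\mapsto-\nu_za'+O(1)$, where $\nu_z:=0$ for $z\notin\Sigma_0$. So its slopes are at most $-\nu_z$. Otherwise, increase $a$ up to the next exceptional value, which can only decrease $\mu_z(a)$. Then apply \eqref{eq_vertex} at that value. Each residue class contains fewer points of $\Sigma_0$, so the induction applies.

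Finally, for $a\ll0$ the function $c_0$ is convex and bounded above, so $\mu_0(a)\leq0$.
\end{proof}

\section{Finiteness theorems and perverse sheaves}\label{chap_finite}

\subsection{Tempered local systems}\label{sec_tempered}
Let $h\in K[z_1,\dots,z_n]$ be non-zero, and $U:=\{h\neq0\}\subset\A^n$. The space $U^\ad$ is the increasing union of the affinoids
$$
U_k:=\{z~|~v(z)\geq-k,\ v(h(z))\leq k\}\qquad(k=1,2,\dots).
$$
If $N$ is large, $U_k$ is stable under translation by $\D(0,Nk)^n$ for every $k$.

\begin{definition}
A local system $F$ on $U$ is {\em tempered}, with exponent $N$, if it is $Nk$-constant on $U_k$ for every $k\geq1$.
\end{definition}

A local system on a smooth curve is said to have bounded ramification if this holds at each point at infinity.

\begin{theorem}\label{th_Hartogs}
For a local system $F$ on $U$, the following are equivalent:
\begin{itemize}
\item[(a)] $F$ has bounded ramification on $U\cap\Delta$, for every line $\Delta\subset\A^n_K$.
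\item[(b)] $F$ is tempered.
\item[(c)] $\gamma^*F$ has bounded ramification for every morphism $\gamma:C\to U$ from a smooth curve over $K$.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly (c) implies (a). Assume (b), and let $x$ be a coordinate at a point at infinity of $C$. The functions $z_i\circ\gamma$ and $1/h\circ\gamma$ are meromorphic there. So there is an integer $M$ such that, for large integers $b$, the circle $\{v(x)=b\}$ is mapped into $U_{Mb}$, and $v(\gamma(x)-\gamma(x'))\geq v(x-x')-Mb$ on this circle. By \eqref{eq_rigid}, $\gamma^*F$ satisfies condition (b) of lemma \ref{lem_criterion}. This gives (c).

Assume (a). Put $d:=\deg h+1$, and let $H\in K^+[z_0,\dots,z_n]$ be a scalar multiple of $z_0^dh(z/z_0)$ with non-zero reduction. Let $\widehat F$ be the inverse image of $F$ on the cone $\{H\neq0\}\subset\A^{n+1}$. A line of $\A^{n+1}$ projects either to a point or birationally to a line of $\P^n$, so $\widehat F$ also satisfies (a). Set
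$$
W_k:=\{z\in\A^{n+1}~|~v(z)\geq0,\ v(H(z))\leq k\}.
$$
There is an $M$ such that $z\mapsto p^k(1,z)$ maps $U_k$ into $W_{Mk}$ for all $k$. Hence it suffices to find $N'$ such that $\widehat F$ is $N'k$-constant on $W_k$ for all $k\geq1$.

After a change of coordinates in $\mathrm{GL}_{n+1}(K^+)$, we may assume that $H$ takes unit values at the basis vectors. Then $H$ is, up to a unit, monic of degree $d$ in each variable. We treat one direction at a time, say the last one, and write $z=(u,w)$ with $u\in\A^n$.

\begin{claim}\label{cl_Baire}
There exist $u_0\in(K^+)^n$ and integers $\alpha\geq0$, $N\geq2$ with the following property. For all $k\geq1$ and all $(u,w)\in W_k(K)$ with $v(u-u_0)\geq\alpha$, the sheaf $\widehat F$ is constant on $\{u\}\times\D(w,Nk)$.
\end{claim}
\begin{pfclaim}
For $N\geq2$, let $A_N$ be the set of $u\in(K^+)^n$ such that the conclusion holds for all $k$ and all $w$ with $(u,w)\in W_k(K)$.

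Every $u$ lies in some $A_N$. Indeed, the roots $w_i$ of $H(u,\cdot)$ lie in $K^+$, so $v(w-w_i)\leq k$ for $(u,w)\in W_k$. We apply lemma \ref{lem_criterion}(c) near each root, and lemma \ref{lem_Taylor}(iii) on the rest of the unit disc.

Each $A_N$ is closed. Indeed, let $(u,w)\in W_k(K)$, and let $u'\in A_N$ be close enough to $u$. Then $(u',w)\in W_k$. By lemma \ref{lem_Taylor}(iii) and \eqref{eq_rigid}, the restrictions of $\widehat F$ to $\{u\}\times\D(w,Nk)$ and to $\{u'\}\times\D(w,Nk)$ are isomorphic.

By Baire's theorem, some $A_N$ contains a polydisc.
\end{pfclaim}

The morphism $(u,H):\A^{n+1}\to\A^{n+1}$ is finite, and free with basis $1,w,\dots,w^{d-1}$. For integers $a$ and $k\geq0$, consider the affinoid
$$
W(a,k):=\{v(u-u_0)\geq a,\ 0\leq v(H)\leq k\}.
$$
We have $W(0,k)=W_k$. A function $f$ on $W(a,k)$ has a unique expansion $\sum f_{iJl}\,w^i(u-u_0)^JH^l$, with $0\leq i<d$, $J\in\mathbb N^n$ and $l\in\mathbb Z$. The Banach norm of this affinoid is given by
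$$
v_{a,k}(f):=\inf_{i,J,l}\bigl(v(f_{iJl})+a|J|+k\min(l,0)\bigr).
$$
It is equivalent to the supremum norm, because $W(a,k)$ is reduced. The expression in parentheses is affine in $(a,k)$, so
\set\begin{equation}\label{eq_three-circles}
2v_{0,k}(f)\geq v_{\alpha,2k}(f)+v_{-\alpha,0}(f)\qquad\text{for $f\in\cO(W(-\alpha,2k))$.}
\end{equation}
By lemma \ref{lem_Taylor}(iii), choose an integer $M'\geq1$ such that $\widehat F$ is $M'$-constant on $W(-\alpha,0)$. It does not depend on $k$.

Now fix $k$, apply \eqref{subsec_Taylor} to $Y:=W(-\alpha,2k)$, and take $g\in\cO(I)$. By claim \ref{cl_Baire} and lemma \ref{lem_Taylor}(ii), the sequence $v_{\alpha,2k}(g_j)+2Nkj$ is bounded below. By lemma \ref{lem_Taylor}(i), so is $v_{-\alpha,0}(g_j)+M'j$. By \eqref{eq_three-circles}, so is $v_{0,k}(g_j)+(Nk+M'/2)j$. Hence $\sum g_j\tau^j$ converges on $W_k\times\D(0,Nk+M')$. By lemma \ref{lem_Taylor}(i), $\widehat F$ is $(N+M')k$-constant on $W_k$ in the last direction.
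\end{proof}

\subsection{Families of curves}\label{sec_families}
Let $S:=\{h_0\neq0\}$ be a non-empty open subset of $\A^n$, with $n\geq1$ and coordinates $s$. Let $h_1\in K[s,y]$ have degree $r\geq1$ in $y$, and suppose that its leading coefficient and its discriminant are invertible on $S$. Put $h:=h_0h_1$, and let
$$
f:X:=\{h\neq0\}\to S
$$
be the projection. We fix a tempered local system $F$ on $X$, with exponent $N$. The affinoids $X_k$ are defined as in section \ref{sec_tempered}. The constants $N_0,N_1,N_2$ below depend only on these data.

\sset\subsubsection{}\label{subsec_estimates}
For a point $s$ of $S$, the fibre $X_s$ is the complement in $\P^1$ of $\infty$ and of the roots $y_1,\dots,y_r$ of $h(s,\cdot)$. We use the coordinates $1/y$ and $y-y_i$ at these punctures. The scheme $Z:=\{h_1=0\}\subset\A^1_S$ is finite \'etale over $S$. The restriction of $F$ near $Z$ is a family of germs over $Z$. Let $E$ be the direct sum of its direct image to $S$ and of the family of germs at $\infty$. Then $\delta(s,b):=\delta_{E_s}(b)$ is the sum of the Swan functions of $F_{|X_s}$ at its $r+1$ punctures. Set
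$$
\lambda(s):=\max(1,-v(s),v(h_0(s))).
$$
Any element $g$ that is integral over the ring of $S$ satisfies $-v(g)=O(\lambda(s))$ above $s$. So we can choose $N_0\geq1$ such that $b_*(s):=N_0\lambda(s)$ is strictly larger than all the numbers
$$
-v(y_i),\qquad|v(y_i-y_j)|\ \ (i\neq j),\qquad|v(\partial_yh(s,y_i))|,\qquad|v(h^{\mathrm{top}}(s))|
$$
where $h^{\mathrm{top}}$ is the leading coefficient of $h$. For $b\geq b_*(s)$, the closed discs of depth $b$ around the punctures are disjoint. On the circle $\{v(y-y_i)=b\}$ we have $v(h)=b+v(\partial_yh(s,y_i))$. This has two consequences.
\begin{itemize}
\item[(a)] For $b\geq b_*(s)$, the circles of depth $b$ around the punctures lie in $X_k$ for every $k\geq2b$.
\item[(b)] For $k\geq2b_*(s)$, the fibre of $X_k$ over $s$ is the affinoid $X_s(\underline b)$ of \eqref{subsec_truncate}, with $b_\infty=k$ and $b_i=k-v(\partial_yh(s,y_i))$. All these numbers are at least $k/2$.
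\end{itemize}
From (a), temperedness and lemma \ref{lem_integral}, we get a constant $N_1$ such that
$$
\delta(s,b)\leq N_1b\qquad\text{for all $s$ and all $b\geq b_*(s)$.}
$$
Hence $\ssw(E_s)\leq N_1$. Let $m$ be the maximum of $\ssw(E_s)$ over all points $s$. We call $s$ {\em good} if $\ssw(E_s)=m$, and {\em bad} otherwise. The function $c$ of \eqref{eq_def-c} satisfies
\set\begin{equation}\label{eq_upper}
c(s)\leq\delta(s,b_*(s))\leq N_1b_*(s).
\end{equation}
If $s$ is good, then $\delta(s,b)-mb$ has slope at most $-1$ until it reaches its final value $c(s)$. So $\delta(s,\cdot)$ is affine for $b\geq(N_1+1)b_*(s)-c(s)$. Its $r+1$ summands are convex, so they are affine there as well. By (b) and lemma \ref{lem_truncate}(iii), we conclude that for good $s$
\set\begin{equation}\label{eq_core}
R\Gamma_c(X_{k,s},F)\xrightarrow{\ \sim\ }R\Gamma_c(X_s,F)\qquad\text{if }\ k/2\geq(N_1+1)b_*(s)-c(s).
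\end{equation}

\begin{lemma}\label{lem_pole}
Let $s_0\in S(L)$, and put $N_2:=2N+1$.
\begin{enumerate}
\item If $s_0$ is good, then every point of a small polydisc around $s_0$ in $S_L$ is good.
\item If $s_0$ is bad, then $c(s)\leq-v(s-s_0)/N_2+O(1)$ near $s_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The roots $y_i(s)$ are analytic functions near $s_0$. Let $b$ be a large integer, and suppose that $v(s-s_0)\geq N_2b$. Then $v(y_i(s)-y_i(s_0))\geq2Nb$. The circles of depth $b$ over $s_0$ lie in $X_{2b}$. By \eqref{eq_rigid}, $F$ has isomorphic restrictions to the corresponding circles over $s$ and over $s_0$. Therefore $\delta(s,b)=\delta(s_0,b)$.

If $s_0$ is good, fix a large $b$. For $s$ near $s_0$ we get $\ssw(E_s)\geq\delta(s,b+1)-\delta(s,b)=m$. If $s_0$ is bad, then $\delta(s_0,b)\leq(m-1)b+O(1)$. Hence $c(s)\leq\delta(s,b)-mb\leq-b+O(1)$, and we take for $b$ the integer part of $v(s-s_0)/N_2$.
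\end{proof}

\begin{proposition}\label{prop_generic}
There is a dense Zariski open subset $V\subset S$ all of whose points are good.
\end{proposition}
\begin{proof}
Suppose not, so that the images of the bad points are dense in the scheme $S$.

\begin{claim}\label{cl_dense}
For every overfield $L$, every non-empty Zariski open subset of $S_L$ contains a good point and a bad point, with values in an overfield of $L$.
\end{claim}
\begin{pfclaim}
Good points exist by the definition of $m$. After enlarging $L$, they fill a polydisc by lemma \ref{lem_pole}(i), and a polydisc is Zariski dense.

Next, let $g=\sum g_i\otimes l_i$ be a non-zero regular function on $S_L$, where the $l_i\in L$ are linearly independent over $K$ and $g_1\neq0$. Choose a bad rank one point $s$ of $S^\ad$ with $g_1(s)\neq0$, and let $\cH(s)$ be its completed residue field. Then $g$ has non-zero image in $\cH(s)\otimes_KL$. Since $K$ is algebraically closed, the tensor product norm on this ring is multiplicative (\cite[Cor.3.14]{Poi}). It defines a point of $S_L$ above $s$, hence a bad point, at which $g$ does not vanish.
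\end{pfclaim}

\begin{claim}\label{cl_interpolate}
Let $e\geq1$, and $k:=\binom{n+e}{n}-n$. Any $k+1$ general points of\/ $\P^n$ lie on a smooth connected curve of degree $e^{n-1}$.
\end{claim}
\begin{pfclaim}
The tuples that impose $k+1$ independent conditions on forms of degree $e$ make up an open set. Over this set, the forms vanishing at the tuple form a vector bundle of rank $n-1$. The condition that they cut out a smooth curve, transversally, is open. Such a curve is a complete intersection, hence connected, and of degree $e^{n-1}$.

It remains to see that the resulting open set is not empty. Take any smooth complete intersection of $n-1$ hypersurfaces of degree $e$. The restrictions to it of the forms of degree $e$ span a space of dimension $k+1$. So it contains $k+1$ points imposing independent conditions.
\end{pfclaim}

By claim \ref{cl_dense} we can choose, one after the other, a good point $z_0$ and bad points $z_1,\dots,z_k$ of $S$, so that the tuple lies in the open set of claim \ref{cl_interpolate}. Let $\overline C\subset\P^n_L$ be the resulting curve, over a common overfield $L$. We apply proposition \ref{prop_Jensen} to the restriction of $E$, with
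$$
\Sigma:=\{z_1,\dots,z_k\}\cup(\overline C\setminus S_L).
$$
By lemma \ref{lem_pole}, $c$ is finite near $z_0$, and we can take $\nu_{z_i}=1/N_2$ for $i=1,\dots,k$. At a point $z\in\overline C\setminus S_L$ we have $\lambda\leq\kappa_zv(\pi_z)+O(1)$, where $\kappa_z$ is the largest order of pole at $z$ of the functions $s_1,\dots,s_n,1/h_0$. By \eqref{eq_upper} we can take $\nu_z=-N_0N_1\kappa_z$. By B\'ezout's theorem, $\sum\kappa_z\leq(1+\deg h_0)e^{n-1}$. Hence
$$
\binom{n+e}{n}-n\leq N_0N_1N_2(1+\deg h_0)\cdot e^{n-1}.
$$
This is false for large $e$.
\end{proof}

\begin{theorem}\label{th_curves}
With $V$ as in proposition {\em\ref{prop_generic}}, each $G^i:=(R^if_!F)_{|V}$ is a local system. Its inverse image on every smooth curve $\gamma:C\to V$ has bounded ramification.
\end{theorem}
\begin{proof}
The first part adapts the proof of \cite[Th.2.3.30(ii)]{Ram2}. Let $W\subset V^\ad$ be an affinoid open subset, and $f_k:X_k\times_SW\to W$ the projection. We only consider integers $k\geq2\sup_Wb_*$. By \eqref{subsec_Huber}(a), the sheaves $G^i_k:=R^if_{k!}F$ are constructible. Their colimit is $G^i_{|W}$. By lemma \ref{lem_truncate}(i) and \eqref{subsec_Huber}(d), they vanish for $i\neq1,2$, and the transition maps are injective for $i=1$ and surjective for $i=2$. So the constructible function $\chi_k:=\dim G^1_k-\dim G^2_k$ increases with $k$.

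At a rank one point, the stalks of $G^1$ and $G^2$ are finite dimensional. By \eqref{eq_GOS}, the difference of their dimensions is the constant $\chi:=m+(r-1)\rk F$. The same holds at every adic point, by \eqref{subsec_Huber}(b). Hence the constructible sets $\{\chi_k=\chi\}$ increase and cover $W$. Since the constructible topology is compact, one of them equals $W$. From that index on, the transition maps are isomorphisms. So $G^i_{|W}$ is constructible, and it is a local system by \eqref{subsec_Huber}(b,c).

Now let $t$ be a coordinate at a point at infinity of $C$. The function $a\mapsto c(\gamma(\eta_a))$ is finite and convex for large $a$, so it is bounded below by an affine function. Moreover, $\gamma$ is given by meromorphic functions. Hence there is an integer $M\geq1$ such that, for all large integers $a$ and all points $t,t'$ of valuation $a$,
$$
c(\gamma(\eta_a))\geq-Ma,\qquad b_*(\gamma(t))\leq Ma,\qquad v(\gamma(t)-\gamma(t'))\geq v(t-t')-Ma.
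$$
Put $k:=2(N_1+2)Ma$. Let $t_0$ be generic of depth $a$, and set $D:=\D(t_0,Nk+Ma)$. Every point of $D$ lies over $\eta_a$. So \eqref{eq_core} applies at $\gamma(t)$ for every point $t$ of $D$. By base change and \eqref{subsec_Huber}(d), the sheaf $\gamma^*G^i$ on $D$ is therefore the $i$-th direct image with proper supports of $F$ under $X_k\times_SD\to D$.

On the other hand, $v(\gamma(t)-\gamma(t_0))\geq Nk$ on $D$, and $F$ is $Nk$-constant on $X_k$. Hence $X_k\times_SD=D\times X_{k,\gamma(t_0)}$, and by \eqref{eq_rigid} the sheaf $F$ on this product comes from the second factor. It follows that $\gamma^*G^i$ is constant on $D$. The depth of $D$ is a fixed multiple of $a$, so lemma \ref{lem_criterion} concludes the proof.
\end{proof}

\subsection{The six operations}\label{sec_six}
A $\Lambda$-module on a variety $X$ is {\em Zariski constructible} if it is a local system on each member of a finite partition of $X$ into locally closed subvarieties.

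\begin{definition}\label{def_br}
A Zariski constructible module $F$ has {\em bounded ramification} if, for every morphism $\gamma:C\to X$ from a smooth curve, $\gamma^*F$ is a local system with bounded ramification on a dense open subset of $C$. We denote by $\Dbr(X)$ the full subcategory of $\sD^b(X^\ad_{\text{\'et}},\Lambda)$ of the complexes whose cohomology sheaves are of this kind.
\end{definition}

The condition can be checked on the members of a finite partition. By section \ref{sec_Swan}, it is preserved by kernels, cokernels, extensions and tensor products, and by duals of local systems. It is plainly preserved by inverse images and by extension by zero. Constructible sheaves that come from the scheme $X$ satisfy it (\cite[\S2.3.13]{Ram2}).

\begin{lemma}\label{lem_finite}
Let $g:Y\to X$ be a finite morphism, and $G$ a complex on $Y$, bounded below. Then $G\in\Dbr(Y)$ if and only if $g_*G\in\Dbr(X)$.
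\end{lemma}
\begin{proof}
The functor $g_*$ is exact and faithful, and commutes with base change. So we may take $G$ to be a sheaf. After partitioning $X$ and passing to reduced subschemes, we may assume that $g$ is finite \'etale. Then $G$ is a direct summand of $g^*g_*G$, which gives one implication. For the other, we may also assume that $G$ is a local system. For a smooth affine curve $C\to X$ we have $H^\bullet_c(C,g_*G)=H^\bullet_c(C\times_XY,G)$, and lemma \ref{lem_truncate}(ii) applies.
\end{proof}

For a variety $X$ with structure morphism $a$, we put $\bD:=R\cHom(-,Ra^!\Lambda)$.

\begin{theorem}\label{th_six}
Let $f:X\to Y$ be a morphism of varieties.
\begin{enumerate}
\item The functors $f^*$, $Rf_!$, $Rf_*$, $Rf^!$, $\otimes$ and $R\cHom$ preserve the categories $\Dbr$. In particular, $H^\bullet_c(X,F)$ and $H^\bullet(X,F)$ are finite dimensional for $F\in\Dbr(X)$.
\item Suppose that $f$ is a morphism over a variety $S$, and $F\in\Dbr(X)$. There is a dense open $S'\subset S$ such that the formation of $Rf_*F$ commutes with every base change $T\to S'$, where $T$ is a variety.
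\item The natural map $F\to\bD\bD F$ is an isomorphism for $F\in\Dbr(X)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We begin with $Rf_!$. By partitioning $X$ and $Y$, we may assume that both are affine. Then $f$ is composed of a closed immersion and of projections of the form $\pi:\A^1_S\to S$. So it suffices to treat $R\pi_!F$ for a sheaf $F$. By base change and noetherian induction, we may assume that $S$ is integral and replace it by any dense open subset. Thus we may assume that $S$ is finite \'etale over an open subset of $\A^n$. By lemma \ref{lem_finite} we may even assume that $S$ is open in $\A^n$.

The sheaf $F$ is a local system outside a reduced hypersurface $Z$. After enlarging $Z$ and shrinking $S$, we may assume that $Z=\{h_1=0\}$ is as in section \ref{sec_families}. The contribution of $F_{|Z}$ is covered by lemma \ref{lem_finite}. On the complement of $Z$, the sheaf $F$ is tempered by theorem \ref{th_Hartogs}. We conclude by theorem \ref{th_curves} if $n\geq1$, and by lemma \ref{lem_truncate}(ii) if $n=0$.

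The rest of the proof follows the method of \cite[1.9, 4.3]{Del}. By Nagata's compactification theorem and the case of $Rf_!$, the assertions on $Rf_*$ reduce to open immersions. Let $S$ be an integral variety with generic point $\xi$, let $j:U\to X$ be an open immersion of $S$-varieties, and let $F\in\Dbr(U)$. We call $(j,F)$ {\em admissible} if $Rj_*F$ lies in $\Dbr(X)$ and commutes with every base change $T\to S$.

\begin{claim}\label{cl_admissible}
The pair $(j,F)$ is admissible over a dense open subset of $S$.
\end{claim}
\begin{pfclaim}
We argue by induction on $d:=\dim U_\xi$, for all $S$ at once. The case where $U_\xi$ is empty is trivial. We may assume that $X$ is reduced and that $U$ is dense in it.

{\em Step 1. After shrinking $S$, the pair is admissible on an open subset $X'\subset X$ whose complement is finite over $S$.} Suppose first that $X$ is closed in $\A^r_S$. The generic fibre of each coordinate projection $X\to\A^1_S$ has dimension less than $d$. By induction, the pair is admissible over a dense open subset of $\A^1_S$. Let $X'$ be the union of the preimages of these $r$ open subsets. Its complement has finite generic fibre over $S$, so it is finite after shrinking $S$. In general, we use a finite affine covering of $X$.

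{\em Step 2. The claim holds if $U$ is smooth over $S$ and $F$ is a local system.} The question is local on $X$. So we may assume that $X$ is affine, and then, replacing it by a closure, that $a:X\to S$ is projective. We may assume that $U$ has pure relative dimension $d$. Poincar\'e duality gives
$$
Ra_*Rj_*F\simeq R\cHom(R(aj)_!F^\vee,\Lambda)(-d)[-2d].
$$
After shrinking $S$, the sheaves $R^i(aj)_!F^\vee$ are local systems with bounded ramification. Then $Ra_*Rj_*F$ lies in $\Dbr(S)$, and $R(aj)_*F$ commutes with base change.

Let $u:X'\to X$ be as in Step 1, and let $i$ be the inclusion of its complement. With $G:=Rj_*F$ we have a distinguished triangle
$$
R(au)_!u^*G\to Ra_*G\to(ai)_*i^*G\to.
$$
Its first two terms lie in $\Dbr(S)$. By lemma \ref{lem_finite}, $i^*G$ lies in $\Dbr$, and hence so does $G$. The cone of the base change map for $Rj_*F$ along $T\to S$ is supported on a subvariety that is finite over $T$. Its direct image to $T$ vanishes, by proper base change. So this cone is zero.

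{\em Step 3. The general case.} Choose an open immersion $j':U'\to U$, with $U'_\xi$ dense in $U_\xi$, such that $U'$ is smooth over $S$ and the cohomology sheaves of $F_{|U'}$ are local systems. By Step 2, after shrinking $S$, the pairs $(j',F_{|U'})$ and $(jj',F_{|U'})$ are admissible. Then so is $(j,Rj'_*F_{|U'})$. The cone of $F\to Rj'_*F_{|U'}$ lies in $\Dbr(U)$, and it is supported on $U\setminus U'$. The generic fibre of this set has dimension less than $d$, so the induction hypothesis applies to the cone.
\end{pfclaim}

The claim gives (ii), and for $S=\mathrm{Spec}\,K$ it gives the stability under $Rf_*$. For a closed immersion $i$ with open complement $j$, the triangle $Ri^!F\to i^*F\to i^*Rj_*j^*F\to$ gives the stability under $Ri^!$. Any morphism is locally a closed immersion followed by a smooth morphism, so the case of $Rf^!$ follows by Poincar\'e duality. For $R\cHom$, we may assume that the first argument is $j_!G$, with $j$ a locally closed immersion and $G$ a local system. Then $R\cHom(j_!G,F)=Rj_*(G^\vee\otimes Rj^!F)$. This completes the proof of (i).

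(iii): Let $Q(F)$ be the cone of $F\to\bD\bD F$. We show that, for any $a:X\to S$ with $S$ integral, $Q(F)$ vanishes over a dense open subset of $S$. We argue again by induction on $\dim X_\xi$. The question is local on $X$, so after extending $F$ by zero we may assume that $a$ is projective. The argument of Step 1 shows that, after shrinking $S$, the support of $Q(F)$ is finite over $S$. Verdier duality for the proper morphism $a$ gives $Ra_*Q(F)\simeq Q(Ra_*F)$. The latter vanishes where $S$ is smooth and the sheaves $R^ia_*F$ are local systems. So $Q(F)$ vanishes over that open set. It remains to take $S=\mathrm{Spec}\,K$.
\end{proof}

It follows formally that $\bD$ exchanges $Rf_!$ with $Rf_*$, and $f^*$ with $Rf^!$. The next statement shows that the categories $\Dbr$ cannot be enlarged.

\begin{proposition}\label{prop_maximal}
A bounded Zariski constructible complex $F$ on $X$ lies in $\Dbr(X)$ if and only if $H^\bullet_c(C,\gamma^*F)$ is finite dimensional for every smooth curve $\gamma:C\to X$. Hence every system of categories of such complexes that is stable under $f^*$ and $Rf_!$ is contained in $\Dbr$.
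\end{proposition}
\begin{proof}
Necessity is part of theorem \ref{th_six}. For sufficiency, we may take $C$ affine and such that each $\gamma^*\cH^qF$ is a local system. The groups $H^0_c(C,\gamma^*\cH^qF)$ vanish, and the groups $H^2_c(C,\gamma^*\cH^qF)$ are finite dimensional. By the spectral sequence, the groups $H^1_c(C,\gamma^*\cH^qF)$ are finite dimensional as well. We conclude by lemma \ref{lem_truncate}(ii).
\end{proof}

\subsection{Perverse sheaves}\label{sec_perverse}
Let $\pD^{\leq0}(X)$ consist of the $F\in\Dbr(X)$ such that the support of $\cH^{-i}F$ has dimension at most $i$, for every $i$. Let $\pD^{\geq0}(X)$ consist of the $F$ such that $\bD F\in\pD^{\leq0}(X)$.

\begin{theorem}\label{th_perverse}
This is a bounded $t$-structure on $\Dbr(X)$. Its heart is stable under $\bD$, and all objects of the heart have finite length. The simple objects are the $j_{!*}(G[d])$, where $j:U\to X$ is a smooth connected locally closed subvariety of dimension $d$, and $G$ is an irreducible local system on $U$ with bounded ramification.
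\end{theorem}
\begin{proof}
We may assume that $X$ is reduced, and we argue by noetherian induction. Let $j:U\to X$ be a smooth connected non-empty open subset, of dimension $d$, with closed complement $i:Z\to X$. By theorem \ref{th_six}, $F$ lies in $\pD^{\leq0}$ if and only if $j^*F$ and $i^*F$ do. It lies in $\pD^{\geq0}$ if and only if $j^*F$ and $Ri^!F$ do. Consider the subcategory of $\Dbr(U)$ of complexes whose cohomology sheaves are local systems. There, the two conditions define the standard $t$-structure shifted by $d$.

Glue this $t$-structure to that of $\Dbr(Z)$, by \cite[Th.1.4.10]{BBD}. Theorem \ref{th_six} supplies the required functors. We obtain the desired $t$-structure on the subcategory of $\Dbr(X)$ of complexes whose cohomology sheaves are local systems on $U$. Any two objects lie in such a subcategory for a suitable $U$, so the axioms hold on $\Dbr(X)$.

The assertions on length and on simple objects now follow as in \cite[Th.4.3.1]{BBD}. That proof needs one geometric fact: an irreducible local system $G$ on a smooth connected $U$ stays irreducible on a dense open subset $j':U'\to U$. To check this, let $W\to U^\ad$ be \'etale, with $W$ connected and $G_{|W}$ constant. Then $W\times_UU'$ is connected, being a dense Zariski open subset of a smooth connected rigid space (see \cite{Con}). Hence any local subsystem $G'\subset G_{|U'}$ is constant on $W\times_UU'$. So $j'_*G'$ is a local subsystem of $j'_*j'^*G=G$.
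\end{proof}

\begin{theorem}\label{th_Artin}
\begin{enumerate}
\item If $X$ is affine and $F\in\pD^{\leq0}(X)$, then $H^i(X,F)=0$ for $i>0$.
\item If $f:X\to Y$ is affine, then $Rf_*$ is right $t$-exact and $Rf_!$ is left $t$-exact.
\end{enumerate}
\end{theorem}
\begin{proof}
(i): It suffices to show that $H^i(X,F)=0$ for $i>n$, when $F$ is a sheaf with bounded ramification and $X$ is affine of dimension $n$. By Noether normalization and induction on $n$, we may assume that $X=\A^n$, and that $F$ is the extension by zero of a local system on an open set $\{h\neq0\}$.

\begin{claim}\label{cl_slack}
For every such $F$, we have $H^i(\A^n,F)=0$ for $i>n+2$.
\end{claim}
\begin{pfclaim}
On an affinoid of dimension $n$, a local system has no cohomology in degrees greater than $n$. This follows from \cite[Th.7.3]{BM} and the comparison theorem \cite[Cor.3.2.2]{Hu2}, since the local system is defined over a finite field.

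Let $W$ be a closed polydisc. Cover it by the affinoids $W'_k:=W\cap\{v(h)\leq k\}$ and $W''_k:=W\cap\{v(h)\geq k\}$. The sheaf $F$ is a local system on $W'_k$ and on $W'_k\cap W''_k$. By the Mayer--Vietoris sequence, $H^i(W,F)\to H^i(W''_k,F)$ is injective for $i>n+1$. But $F_{|W}$ is the filtered colimit of the extensions by zero of the sheaves $F_{|W'_l}$. So any class in $H^i(W,F)$ comes from one of them, and it vanishes on $W''_{l+1}$. Thus $H^i(W,F)=0$ for $i>n+1$. Passing to the limit over an exhaustion of $\A^n$ costs at most one more degree.
\end{pfclaim}

We remove the excess by taking tensor powers, as in \cite[\S7]{BM}. Let $\alpha\in H^i(\A^n,F)$ be non-zero, with $i>n$. By biduality, $H^i(\A^n,F)$ is dual to $H^{-i}_c(\A^n,\bD F)$. So cup product with $\alpha$ is a non-zero map $H^\bullet_c(\A^n,\bD F)\to H^{\bullet+i}_c(\A^n,\bD F\otimes F)$. By the K\"unneth formula for $R\Gamma_c$, cup product with $\alpha^{\boxtimes3}$ induces the third tensor power of this map. Hence $\alpha^{\boxtimes3}$ is a non-zero element of $H^{3i}(\A^{3n},F^{\boxtimes3})$. Since $3i>3n+2$, this contradicts claim \ref{cl_slack}.

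(ii): By duality it suffices to treat $Rf_*$. Let $F\in\pD^{\leq0}(X)$. Suppose that the highest non-zero perverse cohomology sheaf $P$ of $Rf_*F$ has degree $q>0$. Let $Y'\subset Y$ be an affine open subset. By (i) on $Y'$, the map $H^q(f^{-1}Y',F)\to H^0(Y',P)$ is surjective. By (i) on $f^{-1}Y'$, its source vanishes. So $H^0(Y',P)=0$ for every affine open $Y'$.

Choose $Y'$ such that $P_{|Y'}=G[d]$, where $G\neq0$ is a local system on a smooth closed subvariety $Z\subset Y'$ of pure dimension $d$. We may assume that there are functions $x_1,\dots,x_d$ on $Y'$ that define an \'etale map $Z\to\A^d$ whose image contains the origin. For $0\leq r\leq d$, put
$$
Z_r:=Z\cap\{x_1\cdots x_r\neq0,\ x_{r+1}=\dots=x_d=0\}.
$$
For $r\geq1$, the union $Z_r\cup Z_{r-1}$ is smooth and affine of dimension $r$. By (i), the residue map $H^r(Z_r,G)\to H^{r-1}(Z_{r-1},G)(-1)$ of the Gysin sequence is surjective. Since $H^0(Z_0,G)\neq0$, we get $H^d(Z_d,G)\neq0$. But this group is $H^0(Y'',P)$ for the affine open subset $Y'':=Y'\cap\{x_1\cdots x_d\neq0\}$, a contradiction.
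\end{proof}

\subsection{Application: the Fourier transform}\label{sec_Fourier}
Suppose that there is a non-trivial character $\psi:\mu_{p^\infty}\to\Lambda^\times$. The logarithm makes the open unit disc a $\mu_{p^\infty}$-torsor over $\A^1$. Let $\cL_\psi$ be the associated rank one local system. It has Swan conductor $1$ at infinity (\cite[\S2.3.19]{Ram2}), so it lies in $\Dbr(\A^1)$ by theorem \ref{th_Hartogs}. For a regular function $g$ on a variety, we write $\cL_\psi\La g\Ra:=g^*\cL_\psi$.

Let $E$ be a vector bundle of rank $r$ on a variety $S$, and $E'$ its dual. Let $\pi$ and $\pi'$ be the projections of $E\times_SE'$, and $\mu$ the pairing. Following \cite{Ram0}, we put
$$
\cF_\psi(F):=R\pi'_!(\pi^*F\otimes\cL_\psi\La\mu\Ra)[r].
$$
We define $\cF_{\psi,*}$ in the same way with $R\pi'_*$, and we write $\cF'_\psi$ for the transform from $E'$ to $E$.

\begin{theorem}\label{th_Fourier}
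The functor $\cF_\psi$ is a $t$-exact equivalence $\Dbr(E)\to\Dbr(E')$. There are isomorphisms $\cF_\psi\simeq\cF_{\psi,*}$ and $\bD\circ\cF_\psi\simeq\cF_{\psi^{-1}}\circ\bD\,(r)$.
\end{theorem}
\begin{proof}
By theorem \ref{th_six}, all these functors preserve $\Dbr$. The inversion formula says that $\cF'_{\psi^{-1}}(r)$ is a quasi-inverse of $\cF_\psi$ (\cite[Th.7.1.2]{Ram0}). Its proof, as in \cite[Th.1.2.2.1]{Lau2}, uses only base change, the projection formula, the additivity of $\cL_\psi$ and the vanishing of $R\Gamma_c(\A^1,\cL_\psi)$.

The functor $F\mapsto\pi^*F\otimes\cL_\psi\La\mu\Ra[r]$ is $t$-exact, and $\pi'$ is affine. By theorem \ref{th_Artin}, both $\cF_\psi$ and its quasi-inverse are left $t$-exact. Hence both are $t$-exact.

For the remaining assertions we use an argument of Boyarchenko and Drinfeld (see the proof of \cite[Prop.2.3.8]{Ram2}). By Poincar\'e--Verdier duality, $\cF_{\psi,*}(r)$ is right adjoint to $\cF'_{\psi^{-1}}$. So is the quasi-inverse $\cF_\psi(r)$, whence the first isomorphism. The second follows from it, since $\bD\circ\cF_\psi\simeq\cF_{\psi^{-1},*}\circ\bD\,(r)$.
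\end{proof}

In particular, $\cF_\psi$ preserves perverse sheaves, and carries simple ones to simple ones. We also obtain a $p$-adic analytic counterpart of the generic vanishing theorem of Katz and Laumon \cite{KL}.

\begin{corollary}
Let $P\in\Dbr(\A^n)$ be perverse. For each $i$, the linear forms $\xi$ such that $H^i_c(\A^n,P\otimes\cL_\psi\La\xi\Ra)\neq0$ are the $K$-points of a Zariski constructible set of codimension at least $i$. This set is empty for $i<0$.
\end{corollary}
\begin{proof}
The group in question is the stalk at $\xi$ of $\cH^{i-n}\cF_\psi(P)$, and $\cF_\psi(P)$ is perverse.
\end{proof}

\begin{remark}
Let $\Lambda$ be any noetherian ind-finite ring in which $p$ is invertible, as in \cite{Ram2}. Such a ring is artinian. Say that a Zariski constructible $\Lambda$-module has bounded ramification if this holds for its graded pieces under the filtration by the powers of the radical. The functors $f^*$, $Rf_!$, $Rf_*$ and $Rf^!$ commute with restriction of scalars (see \cite[Lemma 2.3.10]{Ram2} for the last one). So theorem \ref{th_six} implies that they preserve bounded ramification for these coefficients as well.
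\end{remark}

\end{document}
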